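# Analytic KAM tori from which almost every orbit escapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that unique continuation fails for small divisor problems in dimension four and higher. A family of analytic torus flows can be quadratic in a parameter, be analytically linearizable for every value of the parameter, and have a bump function as one of its frequencies. We use this to construct, for every $d\ge5$ and every Diophantine $\omega\in\mathbb R^d$, a real-analytic Hamiltonian with a Lagrangian invariant torus of frequency $\omega$ near which almost every orbit escapes. This disproves Herman's conjecture for invariant tori. Most orbits escape in doubly exponential time, which is the fastest possible up to the exponent.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\mathbb T^d_\rho$ be the complex strip $\max_j|\operatorname{Im}\theta_j|<\rho$, with sup norm $\|\cdot\|_\rho$. We use the $\ell^1$ norm for integer vectors and the max norm for actions, and put $B_r=\{I\in\mathbb R^d:|I|<r\}$. A holomorphic function is called *real* if it is real at real points.

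The Gevrey class $G^\sigma$ consists of the real functions on $[-2,2]$ satisfying $\sup|\phi^{(m)}|\le C^{m+1}m!^\sigma$ for some $C$ and all $m$.

### 1.1 Unique continuation in small divisor problems

Kolmogorov [K] suggested that, in an analytic one-parameter family of torus flows, the linearization might depend on the parameter like a monogenic function of Borel. Herman [H1] raised the question of whether such dependence is quasianalytic. For problems with one rotation number, Marmi–Sauzin [MS] and Carminati–Marmi–Sauzin [CMS] proved that the solution is determined by its restriction to any parameter set of positive length.

Our first theorem shows that there is no such principle for flows on $\mathbb T^d$ with $d\ge4$.

**Theorem 1.** *Let $d\ge4$, $\rho>0$ and $\omega\in\mathbb R^d$ with $\omega_1\neq0$. Let $\phi_4,\dots,\phi_d\in G^{21/20}$ be arbitrary functions vanishing at $0$. There are real bounded holomorphic vector fields $A_1,A_2$ on $\mathbb T^d_\rho$ such that, for every $s\in[-1,1]$, the field*
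$$\mathcal X_s=\omega+sA_1+s^2A_2$$
*is conjugate, by an analytic diffeomorphism isotopic to the identity, to the constant field*
$$\omega+\big(0,\,s,\,s^2,\,\phi_4(s),\dots,\phi_d(s)\big).$$

For example, a component of the rotation vector can be constant on an interval of parameters without being constant.

### 1.2 Stability in measure of KAM tori

Consider a real-analytic Hamiltonian
$$H(\theta,I)=\omega\cdot I+O(|I|^2)\tag{1}$$
with $\omega$ Diophantine. Herman conjectured that the torus $\mathcal T_0=\mathbb T^d\times\{0\}$ is always accumulated by a set of invariant tori of positive measure ([H2]; see also [EFK, FK]). Even the weaker question, whether a set of positive measure stays near $\mathcal T_0$ forever, was open. The best previous results are as follows.

* The conjecture holds for $d=2$ (Rüssmann [R], Bruno [B]).
* It holds if the Birkhoff normal form is non-degenerate in the sense of Rüssmann. In general $\mathcal T_0$ is accumulated by invariant tori, possibly of total measure zero (Eliasson–Fayad–Krikorian [EFK]).
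* It fails for Gevrey Hamiltonians when $d\ge4$ [EFK], and for smooth Hamiltonians when $d\ge3$ (Fayad–Saprykina [FS]). It fails for analytic Hamiltonians if $\omega$ is sufficiently Liouville (Farré–Fayad [FF]).
* Analytic Diophantine tori can be Lyapunov unstable, meaning that *some* nearby orbits escape ([FF]; Fayad–Paradela–Saprykina–Seara [FPSS]).
* Outside a set of exponentially small relative measure, orbits starting in $\mathbb T^d\times B_r$ stay near $\mathcal T_0$ for a time $\exp\exp(cr^{-a})$, where $a>0$ (Bounemoura–Farré [BF]).

**Theorem 2.** *Let $d\ge5$, $\omega\in\mathbb R^d\setminus\{0\}$ and $\rho,R,\varepsilon>0$. There is a real holomorphic Hamiltonian $H$ on $\mathbb T^d_\rho\times\{I\in\mathbb C^d:|I|<R\}$, of the form (1) and with $|H-\omega\cdot I|<\varepsilon$, that has the following properties.*

*(a) Lebesgue almost every orbit leaves $\mathbb T^d\times B_R$ in finite time, both forwards and backwards. In particular, the union of all invariant tori has measure zero.*

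*(b) There is $C$ such that, for all small $r$, every point of $\mathbb T^d\times B_r$ outside a set of relative measure $Cr$ leaves $\mathbb T^d\times B_R$ within time $\exp\exp(Cr^{-160})$.*

So Herman's conjecture for tori is false in every dimension $d\ge5$ and for every Diophantine frequency. Part (b) shows that the time scale in [BF] is optimal up to the exponent. The version for maps also fails.

**Corollary 3.** *For $d\ge5$ and $\omega\ne0$ there is a real-analytic exact symplectic embedding $f:\mathbb T^d\times B_2\to\mathbb T^d\times\mathbb R^d$, with $f(\theta,0)=(\theta+\omega,0)$, under which almost every point eventually leaves $\mathbb T^d\times B_2$.*

We do not settle the cases $d=3,4$ of the conjecture, or its analogue for elliptic equilibria. A proof for equilibria is announced in the preprints [G, GvS], and [G] describes the case of tori as similar. Theorem 2 shows that the statement does not carry over to tori.

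### 1.3 Method and credits

We start from the key idea of [BF]. A degenerate frequency map is non-degenerate inside the subspace $V$ spanned by its Taylor coefficients, so its small divisors should be studied inside $V$. That paper uses this idea for finite-time stability. We take the curve $\omega+se_2+s^2e_3$, which spans a three-dimensional $V$, and use its non-degeneracy in two ways.

For real $s$, non-degeneracy makes most parameters non-resonant within $V$, as in [BF]. This enters Lemma 8.

For complex $s$, non-degeneracy spreads the resonances $\zeta_k$ over a two-dimensional region (§2). They are numerous enough that every $G^{21/20}$ function is a sum $\sum c_k/(s-\zeta_k)$ with $c_k$ decaying faster than exponentially in $|k|$ (§3). Each fraction $1/(s-\zeta_k)$ is the time average of an analytic observable along one fixed family of flows (§4–5). The frequency can therefore leave $V$ by a prescribed flat amount, which the Birkhoff normal form does not see.

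We use this freedom to make every $s\neq0$ resonant (§6). Finally we take $s$ proportional to the energy (§7).

Several other ideas are borrowed. Non-quasianalytic series of simple fractions go back to Wolff [W], Denjoy and Beurling; see [S]. The pole cancellation in §4 is modelled on the dressing method of soliton theory [ZS]. The alternating plateaus of §6 come from the Gevrey example in [EFK]. First integrals are used as parameters in [EFK, FF].

Below, $C$ and $c$ denote positive constants that depend only on the fixed data of the statement being proved.

## 2. Complex resonances

Fix $\omega$ with $\omega_1\ne0$. Put
$$\alpha(s)=(\omega_1,\ \omega_2+s,\ \omega_3+s^2),\qquad D_k(s)=k\cdot\alpha(s)\quad(k\in\mathbb Z^3),$$
$$\delta(s)=\operatorname{dist}(s,[-1,1]),\qquad \Omega_j=\{s\in\mathbb C:\delta(s)\le1/j\}.$$

Let $j_0$ be a large integer, depending only on $\omega$. For $j\ge j_0$, let $\Lambda_j^+$ be the set of $k\in\mathbb Z^3$ with $k_3=j^{10}$ such that $D_k$ has a root $\zeta_k$ satisfying
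$$\operatorname{Im}\zeta_k\ge j^{-3},\qquad |\delta(\zeta_k)-1/j|\le3j^{-3}.$$
Set $\zeta_{-k}=\bar\zeta_k$, $\Lambda_j=\Lambda_j^+\cup(-\Lambda_j^+)$ and $\Lambda=\bigcup_{j\ge j_0}\Lambda_j$. For $k\in\Lambda_j$ we then have
$$D_k(s)=k_3(s-\zeta_k)(s-\bar\zeta_k),\qquad|\zeta_k|\le2,\qquad\delta(\zeta_k)\ge\frac1{2j}.\tag{2}$$
For $k\in\Lambda_j$, let $\Delta_k$ be the closed disc with centre $\zeta_k$ and radius $r_k=j^{-11}$.

**Lemma 4.** *If $j_0$ is large enough, then:*

1. *$j^{10}\le|k|\le Cj^{10}$ for $k\in\Lambda_j$, and $\#\Lambda_j\le Cj^{20}$.*
2. *The discs $\Delta_k$, $k\in\Lambda$, are pairwise disjoint and do not meet $\mathbb R$.*
3. *Every $z\in\partial\Omega_j$ is within distance $3j^{-3}$ of at least $j^{10}$ of the points $\zeta_k$, $k\in\Lambda_j$.*

*Proof.* Write $N=j^{10}$. When $k_3=N$, a non-real $\zeta$ is a root of $D_k$ exactly when
$$k_2=-2N\operatorname{Re}\zeta,\qquad k_1\omega_1+k_2\omega_2+N\omega_3=N|\zeta|^2.\tag{3}$$
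This gives assertion 1.

Let $k\ne l$ belong to $\Lambda_j^+$. By (3), either $|\operatorname{Re}(\zeta_k-\zeta_l)|\ge1/(2N)$ or $\big||\zeta_k|^2-|\zeta_l|^2\big|\ge|\omega_1|/N$. Hence $|\zeta_k-\zeta_l|\ge cj^{-10}>2j^{-11}$. No disc meets $\mathbb R$, since $|\operatorname{Im}\zeta_k|\ge j^{-3}$. The discs indexed by $\Lambda_j$ lie in the band $|\delta-1/j|\le4j^{-3}$, and these bands are disjoint for different $j$. This proves assertion 2.

For assertion 3 we may assume $\operatorname{Im}z\ge0$. Let $Q$ be the square with centre $z+2ij^{-3}$ and sides of length $j^{-3}$ parallel to the axes. Its points are within $3j^{-3}$ of $z$ and have imaginary part at least $j^{-3}$. So every solution of (3) with $\zeta\in Q$ has $k\in\Lambda_j^+$.

At least $2Nj^{-3}-1$ of the lines $\operatorname{Re}\zeta=-k_2/(2N)$ meet $Q$. Along each of them, $|\zeta|^2$ covers an interval of length at least $2j^{-6}$ within $Q$. This gives at least $2Nj^{-6}/|\omega_1|-1$ values of $k_1$ for each line. In total there are at least $cj^{11}\ge j^{10}$ roots in $Q$. ∎

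## 3. Gevrey functions as sums over resonances

We use two standard facts about $G^\sigma$ for $\sigma>1$. It is an algebra containing cutoff functions. Its compactly supported elements satisfy $|\hat\phi(\xi)|\le Ce^{-c|\xi|^{1/\sigma}}$.

**Lemma 5.** *If $j_0$ is large enough, then for every $\phi\in G^{21/20}$ there are $c_k\in\mathbb C$ such that*
$$\phi(s)=\sum_{k\in\Lambda}\frac{c_k}{s-\zeta_k}\quad(s\in[-1,1]),\qquad|c_k|\le Ce^{-j^{11}/2}\quad(k\in\Lambda_j).$$

*Proof.* **Step 1: decomposition.** After multiplying by a cutoff equal to $1$ on $[-1,1]$, we may assume that $\phi$ has compact support in $(-2,2)$. For $j>j_0$, let $\phi_j$ be the part of the Fourier inversion integral over $j^{12}\le|\xi|<(j+1)^{12}$. Let $\phi_{j_0}$ be the remaining part.

These functions are entire, and $\phi=\sum_j\phi_j$ on $[-1,1]$. For $j>j_0$,
$$\sup_{\Omega_j}|\phi_j|\le Cj^{11}\exp\big((j+1)^{12}/j-cj^{80/7}\big).$$
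Since $80/7>11$, there is $M$ with $\sup_{\Omega_j}|\phi_j|\le Me^{-j^{11}}$ for all $j\ge j_0$.

**Step 2: one generation of poles.** Let $f$ be holomorphic near $\Omega_j$, and let $N=j^{10}$. We claim that
$$f=\sum_{k\in\Lambda_j}\frac{c_k}{s-\zeta_k}+\tilde f,$$
where $\tilde f$ is holomorphic near $\Omega_{j+1}$ and
$$|c_k|\le Cj^{11N}\sup_{\Omega_j}|f|,\qquad\sup_{\Omega_{j+1}}|\tilde f|\le\tfrac12e^{j^{11}-(j+1)^{11}}\sup_{\Omega_j}|f|.\tag{4}$$

Fix an ordering of $\Lambda_j$. For $z\in\partial\Omega_j$, let $z_1,\dots,z_N$ be the first $N$ of the points given by assertion 3 of Lemma 4. They depend measurably on $z$. Partial fractions in $s$ give
$$\frac1{s-z}=\sum_{p=1}^N\frac1{s-z_p}\prod_{q\ne p}\frac{z-z_q}{z_p-z_q}\;+\;\frac1{s-z}\prod_{p=1}^N\frac{z-z_p}{s-z_p}.\tag{5}$$

The products in the sum have modulus at most $j^{11N}$, because $|z-z_q|\le1$ and $|z_p-z_q|\ge j^{-11}$. For $s\in\Omega_{j+1}$, both $|s-z|$ and $|s-z_p|$ are at least $1/(3j^2)$. So the last term of (5) has modulus at most $3j^2(9/j)^N$.

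Insert (5) into Cauchy's formula for $f$ on $\partial\Omega_j$. This gives the decomposition, the bound on $c_k$, and
$$\sup_{\Omega_{j+1}}|\tilde f|\le Cj^2(9/j)^N\sup_{\Omega_j}|f|$$
with an absolute constant $C$. Since $(j+1)^{11}-j^{11}\le2^{11}N$, the claim follows once $j_0$ exceeds an absolute constant.

**Step 3: iteration.** Put $f_{j_0}=\phi_{j_0}$. Apply Step 2 to $f_j$, and put $f_{j+1}=\tilde f_j+\phi_{j+1}$. By induction, $\sup_{\Omega_j}|f_j|\le2Me^{-j^{11}}$. Hence
$$|c_k|\le C\exp(11j^{10}\log j-j^{11})\le Ce^{-j^{11}/2}\qquad(k\in\Lambda_j).$$
On $[-1,1]$ we have
$$\sum_{j\le J}\phi_j-\sum_{j\le J}\sum_{k\in\Lambda_j}\frac{c_k}{s-\zeta_k}=\tilde f_J,$$
and the right side tends to $0$ as $J\to\infty$. ∎

From now on $j_0$ is fixed.

## 4. A quadratic family on $\mathbb T^3$

We regard vector fields as derivations and write $L_s=\omega_1\partial_1+(\omega_2+s)\partial_2$.

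**Proposition 6.** *For every $\rho>0$ there are real bounded holomorphic functions $b_1,b_2$ on $\mathbb T^3_\rho$ such that the family*
$$X_s=L_s+\big(\omega_3+sb_1(x)+s^2b_2(x)\big)\partial_3$$
*has the following properties.*

*(a) For real $s$, the field $X_s$ is conjugate to $\alpha(s)$ by a diffeomorphism*
$$\Theta_s(x)=(x_1,\ x_2,\ x_3+h(x,s)).$$
*The function $h$ is continuous on $\mathbb T^3_\rho\times\mathbb R$, is real and holomorphic in $x$, and satisfies $|h|,|\partial_3h|\le1/10$.*

*(b) For each $k\in\Lambda$ there is a holomorphic function $w_k$ on $\mathbb T^3_\rho$ with*
$$X_{\zeta_k}w_k=1,\qquad\|w_k\|_\rho\le Ce^{C|k|}.$$

*Proof.* We first replace $\Lambda$ by the finite set $\Lambda'=\bigcup_{j\le J}\Lambda_j$. All bounds will be independent of $J$.

**Step 1: the form of the conjugacy.** Let $t_l(s)=s/(s-\zeta_l)$. Outside the interior of $\Delta_l$ we have $|t_l|\le3/r_l$. Consider families $u=(u_l)_{l\in\Lambda'}$ of bounded holomorphic functions on $\mathbb T^3_{\rho+1}$ such that
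$$\|u\|:=\sum_{l\in\Lambda'}\frac3{r_l}\|u_l\|_{\rho+1}\le\frac1{20},\qquad u_{-l}(x)=\overline{u_l(\bar x)}.\tag{6}$$
They form a closed convex subset of a Banach space. Using the principal logarithm, define
$$h(x,s)=\sum_{l\in\Lambda'}\frac i{l_3}\log\big(1+u_l(x)t_l(s)\big).\tag{7}$$
Let $h_k$ be the same sum without the term $l=k$.

The function $h$ is holomorphic for $s$ near $S=\mathbb C\setminus\bigcup_{l\in\Lambda'}\operatorname{int}\Delta_l$. For $s\in S$ it satisfies $|h|\le2\|u\|\le1/10$. By Cauchy's estimates, its first $x$-derivatives are at most $1/10$ on $\mathbb T^3_\rho\times S$. It is real, and $h(x,0)=0$.

Since the discs are disjoint, $h_k$ is also holomorphic for $s$ near $\Delta_k$. On $\Delta_k$ it is bounded by $1/10$ and is $2$-Lipschitz as a function of $u$. Moreover $\overline{h_k(\bar x,\bar s)}=h_{-k}(x,s)$.

**Step 2: the choice of $u$.** By Lemma 4 we can choose $\kappa>0$ with
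$$6\kappa\sum_{k\in\Lambda}|k|\,r_k^{-1}e^{-|k|}\le\frac1{20}.$$
Put $a_k=\kappa e^{-(\rho+3)|k|}$, and define
$$T(u)_k(x)=a_k\exp\big(ik\cdot x+ik_3h_k(x,\zeta_k)\big).$$
Then
$$\|T(u)_k\|_{\rho+1}\le\kappa e^{-|k|},\qquad\|T(u)_k-T(u')_k\|_{\rho+1}\le2\kappa|k|e^{-|k|}\,\|u-u'\|.$$
The map $T$ also preserves the symmetry in (6). So it is a contraction of the set (6) into itself.

Let $u$ be its fixed point, and put $E_k(x,s)=\exp(-ik\cdot x-ik_3h_k(x,s))$. The fixed point equation reads
$$u_k(x)\,E_k(x,\zeta_k)=a_k.\tag{8}$$

**Step 3: the vector field has no singularities in $s$.** For $x\in\mathbb T^3_\rho$ and $s$ near $S$, define
$$\beta(x,s)=\frac{\omega_3+s^2-L_sh}{1+\partial_3h},\qquad X_s=L_s+\beta\,\partial_3.\tag{9}$$
By this definition, $X_s\Theta_s=\alpha(s)$. We show that $\beta$ extends holomorphically across each $\Delta_k$.

For $s$ near $\partial\Delta_k$, the function
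$$Z_k:=e^{-ik\cdot\Theta_s(x)}=E_k\,(1+u_kt_k)$$
satisfies $X_sZ_k=-iD_k(s)Z_k$. Put
$$W_k=Z_k-a_kt_k=E_k+t_k\,(u_kE_k-a_k).$$
By (8), the last expression is holomorphic for $s$ in a neighbourhood of the whole disc $\Delta_k$. The function $a_kt_k(s)$ does not depend on $x$, so $X_sW_k=X_sZ_k$. Using (2), we obtain
$$L_sW_k+\beta\,\partial_3W_k=-iD_k(s)W_k-ia_kk_3\,s(s-\bar\zeta_k)\tag{10}$$
for $s$ near $\partial\Delta_k$.

On $\partial\Delta_k$ we have
$$\frac{\partial_3W_k}{-ik_3E_k}=(1+\partial_3h)(1+u_kt_k),$$
and the right side is within $1/5$ of $1$. The left side is holomorphic on $\Delta_k$. By the maximum principle it is within $1/5$ of $1$ throughout the disc, so $\partial_3W_k$ has no zero there. Solving (10) for $\beta$ gives the required extension, and (10) then holds on all of $\Delta_k$.

Thus $\beta$ is entire in $s$. By (9), $|\beta|\le C|s|^2$ for $|s|\ge3$, and $\beta(x,0)=\omega_3$. Liouville's theorem gives
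$$\beta=\omega_3+sb_1(x)+s^2b_2(x).$$
The functions $b_1,b_2$ are real and holomorphic. They are bounded independently of $J$, by Cauchy's estimates on $|s|=3$.

**Step 4: the functions $w_k$.** At $s=\zeta_k$, equation (10) becomes
$$X_{\zeta_k}W_k(\cdot,\zeta_k)=-ia_kk_3\,\zeta_k(\zeta_k-\bar\zeta_k).$$
The right side is a constant of modulus at least $2a_kj^{10}j^{-6}\ge a_k$. Let $w_k$ be $W_k(\cdot,\zeta_k)$ divided by this constant.

On $\mathbb T^3_\rho\times\partial\Delta_k$ we have $|W_k|\le e^{(\rho+1)|k|}+3a_k/r_k$. The maximum principle now gives $\|w_k\|_\rho\le Ce^{(2\rho+4)|k|}$.

**Step 5: the limit $J\to\infty$.** By Montel's theorem and a diagonal argument, along a subsequence the functions $b_1$, $b_2$, $u_k$ and $w_k$ converge locally uniformly, for every $k$. The bound $\|u_l\|_{\rho+1}\le\kappa e^{-|l|}$ dominates the series (7) uniformly for real $s$. So $h$ and its $x$-derivatives also converge, and the limit is continuous in $(x,s)$.

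The identities $X_s\Theta_s=\alpha(s)$ and $X_{\zeta_k}w_k=1$ pass to the limit, as do all the bounds. Finally, $\Theta_s$ is a diffeomorphism of $\mathbb T^3$ because $1+\partial_3h\ge9/10$. ∎

## 5. Proof of Theorem 1

Fix $\rho$, and apply Proposition 6 with $\rho+1$ in place of $\rho$.

**Proposition 7.** *Let $\phi\in G^{21/20}$ with $\phi(0)=0$. There are real bounded holomorphic functions $g_1,g_2$ on $\mathbb T^3_\rho$, and a continuous function $\Gamma$ on $\mathbb T^3_\rho\times[-1,1]$, real and holomorphic in $x$, such that*
$$sg_1+s^2g_2+X_s\Gamma=\phi(s).\tag{11}$$
*Moreover, for each $m\ge1$ there is a real holomorphic function $\Gamma^{[m]}$ on $\mathbb T^3_\rho\times\mathbb C$ with*
$$|\Gamma-\Gamma^{[m]}|\le Ce^{-c\sqrt m}\ \text{ on }\mathbb T^3_\rho\times[-1,1],\qquad|\Gamma^{[m]}|\le C2^m\ \text{ on }\mathbb T^3_\rho\times\{|s|\le1\}.\tag{12}$$

*Proof.* The function $\phi(s)/s=\int_0^1\phi'(ts)\,dt$ belongs to $G^{21/20}$. Let $c_k$ be its coefficients from Lemma 5. Since $|k|\le Cj^{10}$ on $\Lambda_j$,
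$$\sum_{k\in\Lambda_j}|c_k|\,\|w_k\|_{\rho+1}\le Ce^{-j^{11}/3}.\tag{13}$$

We have $X_s-X_\zeta=(s-\zeta)\big(\partial_2+(b_1+(s+\zeta)b_2)\partial_3\big)$. Together with $X_{\zeta_k}w_k=1$, this gives
$$X_s\frac{w_k}{s-\zeta_k}=\frac1{s-\zeta_k}+\partial_2w_k+(b_1+\zeta_kb_2)\partial_3w_k+s\,b_2\partial_3w_k.$$
Therefore (11) holds with
$$\Gamma=s\sum_k\frac{c_kw_k}{s-\zeta_k},\qquad g_1=-\sum_kc_k\big(\partial_2w_k+(b_1+\zeta_kb_2)\partial_3w_k\big),\qquad g_2=-b_2\sum_kc_k\partial_3w_k.$$
These series and their $x$-derivatives converge uniformly, by (13), (2) and Cauchy's estimates.

Put $v_k=1-(s-\zeta_k)(s-\bar\zeta_k)/9$. Define $\Gamma^{[m]}$ by replacing each $1/(s-\zeta_k)$ in $\Gamma$ with the polynomial
$$\frac{1-v_k^m}{s-\zeta_k}=\frac{s-\bar\zeta_k}9\,\big(1+v_k+\dots+v_k^{m-1}\big).$$
For complex $|s|\le1$ we have $|v_k|\le2$, which gives the second bound in (12). For $s\in[-1,1]$ and $k\in\Lambda_j$ we have $0\le v_k\le1-1/(36j^2)$. Hence
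$$|\Gamma-\Gamma^{[m]}|\le C\sum_jj\exp\Big(-\frac{j^{11}}3-\frac m{36j^2}\Big)\le Ce^{-c\sqrt m},$$
where we used $j^2/6+m/(36j^2)\ge c\sqrt m$.

Finally, replace each function $F$ constructed above by $\frac12\big(F(x,s)+\overline{F(\bar x,\bar s)}\big)$. This makes the functions real. It preserves (11) and (12), because $X_s$ and $\phi$ are real. ∎

*Proof of Theorem 1.* Write $x=(\theta_1,\theta_2,\theta_3)$. Apply Proposition 7 to each $\phi_\iota$, $4\le\iota\le d$, and set
$$\mathcal X_s=X_s+\sum_{\iota=4}^d\big(\omega_\iota+sg_{\iota,1}(x)+s^2g_{\iota,2}(x)\big)\partial_\iota.\tag{14}$$
The change of coordinates
$$\xi=\Theta_s(x),\qquad Y_\iota=\theta_\iota+\Gamma_\iota(x,s)\tag{15}$$
is an analytic diffeomorphism of $\mathbb T^d$ isotopic to the identity. In these coordinates the flow is $\dot\xi=\alpha(s)$, $\dot Y_\iota=\omega_\iota+\phi_\iota(s)$. ∎

## 6. Resonance and drift at every scale

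From now on $d\ge5$.

### 6.1 The frequencies

For $n\ge0$, let $J_n=\{s\in\mathbb R:2^{-n-1}\le|s|\le2^{-n}\}$. Let $\iota(n)=4$ for even $n$ and $\iota(n)=5$ for odd $n$.

By Bertrand's postulate there are primes $q_n$ with
$$\exp(2^{40n})\le q_n\le4\exp(2^{40n}).$$
They are distinct. Choose integers $p_n$, not divisible by $q_n$, such that
$$\eta_n:=\omega_1p_n/q_n-\omega_{\iota(n)}\quad\text{satisfies}\quad|\eta_n|\le|\omega_1|/q_n.$$
This is possible because two consecutive integers satisfy the inequality.

Take $\chi\in G^{41/40}$, equal to $1$ on $J_0$ and supported in $\{0.4<|s|<1.2\}$, and extend it by zero to $\mathbb R$. Put
$$\phi_\iota(s)=\sum_{n:\ \iota(n)=\iota}\eta_n\,\chi(2^ns)\quad(\iota=4,5),\qquad\phi_\iota=0\quad(\iota>5).$$

The inequality $t^m\le m!\,e^t$ with $t=2^{40n}$ gives $2^{nm}\le m!^{1/40}q_n^{1/40}$. Since $\sum_n q_n^{-39/40}<\infty$, it follows that $\phi_\iota\in G^{21/20}$. Also $\phi_\iota(0)=0$. The terms of each sum have disjoint supports, so
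$$\omega_{\iota(n)}+\phi_{\iota(n)}(s)=\omega_1p_n/q_n\qquad\text{for all }s\in J_n.\tag{16}$$

Let $\mathcal X_s$ be the family (14) for these functions.

### 6.2 The potential

Apply (12) to $\Gamma_{\iota(n)}$, with $m$ a sufficiently large multiple of $(\log q_n)^2$. This gives real holomorphic functions $\tilde\Gamma_n$ with
$$q_n|\tilde\Gamma_n-\Gamma_{\iota(n)}|\le\tfrac12\quad\text{on }\mathbb T^3_\rho\times[-1,1],\tag{17}$$
and with $|\tilde\Gamma_n|\le\exp(C2^{80n})$ on $\mathbb T^3_\rho\times\{|s|\le1\}$. Define the phases
$$\vartheta_n(\theta,s)=q_n\big(\theta_{\iota(n)}+\tilde\Gamma_n(x,s)\big)-p_n\theta_1.$$

On $\mathbb T^d_\rho\times\{|s|\le1\}$ we have $|\operatorname{Im}\vartheta_n|\le\exp(C2^{80n})$. Put $\lambda_n=\exp(-\exp(C_12^{80n}))$, with $C_1$ large. Then the series
$$U(\theta,s)=\sum_{n\ge0}\frac{\lambda_n}{q_n}\cos\vartheta_n(\theta,s)$$
converges uniformly on that set to a real bounded function, holomorphic in the interior. Define
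$$K(\theta,I,s)=\mathcal X_s(\theta)\cdot I+s^2U(\theta,s).$$

For fixed real $s$, Hamilton's equations for $K$ give $\dot\theta=\mathcal X_s(\theta)$. The equation for $I$ is affine with bounded coefficients, so solutions exist for all time. Since $\mathcal X_s$ depends only on $x$,
$$\dot I_\iota=s^2\sum_{m:\ \iota(m)=\iota}\lambda_m\sin\vartheta_m\qquad(\iota=4,5).\tag{18}$$

### 6.3 The drift

**Lemma 8.** *For $n\ge0$ and $0<\gamma<1$ there is a set $\mathcal N_{n,\gamma}\subset\mathbb T^d\times J_n$, of measure at most $C\gamma$, with the following property. Every solution of $K(\cdot,\cdot,s)$ with $s\in J_n$ and $(\theta(0),s)\notin\mathcal N_{n,\gamma}$ satisfies*
$$|I(t)-I(0)|\ge4^{-n-1}\gamma\lambda_n|t|-Cq_n^2\gamma^{-2}\qquad(t\in\mathbb R).$$
*The constant $C$ is independent of $n$ and $\gamma$.*

*Proof.* Let $s\in J_n$ and $\iota=\iota(n)$. Below, $m$ runs over the indices with $\iota(m)=\iota$. In the coordinates (15),
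$$e^{i\vartheta_m}=e^{i\Psi_m}F_m,\qquad\Psi_m=q_mY_\iota-p_m\theta_1,\qquad F_m=e^{iq_m(\tilde\Gamma_m-\Gamma_\iota)}.$$

By (17), $|F_m|\le2$ on $\mathbb T^3_\rho$ and $|F_m-1|\le1/2$ on $\mathbb T^3$. By Proposition 6(a), the derivatives of $\Theta_s^{-1}$ of any fixed order are bounded uniformly in $s$. We may therefore expand $F_m=\sum_{k\in\mathbb Z^3}f_{m,k}(s)e^{ik\cdot\xi}$ with
$$|f_{m,k}|\le C(1+|k|)^{-12},\qquad|f_{n,0}|\ge\tfrac12,\tag{19}$$
uniformly in $m$ and $s$.

By (16), along an orbit the term $e^{i\Psi_m+ik\cdot\xi}$ rotates with frequency
$$\nu_{m,k}=\frac{\omega_1\ell}{q_n}+k_2(\omega_2+s)+k_3(\omega_3+s^2),\qquad\ell=q_mp_n+(k_1-p_m)q_n.$$
In particular $\nu_{n,0}=0$. We now bound all the other frequencies from below. Write $k'=(k_2,k_3)$.

Suppose $k'=0$. If $\ell=0$, then $q_n$ divides $q_mp_n$, which forces $m=n$ and then $k_1=0$. So $|\nu_{m,k}|\ge|\omega_1|/q_n$ unless $(m,k)=(n,0)$.

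To treat $k'\neq0$, we exclude all $s$ such that
$$\big|\omega_1\ell/q_n+k_2(\omega_2+s)+k_3(\omega_3+s^2)\big|<\gamma^2q_n^{-2}|k'|^{-8}$$
for some $\ell\in\mathbb Z$ and some $k'\ne0$. The polynomial on the left has degree one or two, and its leading coefficient is a non-zero integer. So each pair $(\ell,k')$ excludes a set of measure at most $4\gamma q_n^{-1}|k'|^{-4}$. For a given $k'$, at most $Cq_n|k'|$ values of $\ell$ exclude any point of $[-1,1]$. The total excluded measure is at most
$$C\gamma\sum_{k'\in\mathbb Z^2\setminus\{0\}}|k'|^{-3}\le C\gamma.$$

For the remaining $s$, the terms of (18) with $(m,k)\ne(n,0)$ contribute to $I_\iota(t)-I_\iota(0)$ at most
$$\sum_{(m,k)\ne(n,0)}\frac{2\lambda_m|f_{m,k}|}{|\nu_{m,k}|}\le Cq_n^2\gamma^{-2}\sum_m\lambda_m\sum_{k\in\mathbb Z^3}(1+|k|)^{-4}\le Cq_n^2\gamma^{-2}.$$

The term $(n,0)$ contributes exactly $t\,s^2\lambda_n\operatorname{Im}\big(f_{n,0}(s)e^{i\Psi_n}\big)$, where $\Psi_n$ is constant along the orbit. We also exclude the pairs $(\theta,s)$ at which this imaginary part has modulus less than $\gamma$. As $\theta_\iota$ runs over $\mathbb T$ with the other variables fixed, $\Psi_n$ is uniformly distributed. So, by (19), this removes a set of measure at most $C\gamma$.

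Since $s^2\ge4^{-n-1}$ on $J_n$, the lemma follows. ∎

## 7. Proofs of Theorem 2 and Corollary 3

After permuting the coordinates, we may assume $\omega_1\ne0$.

**Construction of $H$.** Let $M$ bound $|K|$ on $\mathbb T^d_\rho\times\{|I|<R\}\times\{|s|\le1\}$. Then $|\partial_sK|\le2M$ for $|s|\le1/2$. Choose $\mu>0$ with $4\mu M\le1$ and $2\mu M^2<\varepsilon$.

The map $E\mapsto K(\theta,I,\mu E)$ sends the disc $|E|\le M$ into itself, with Lipschitz constant at most $1/2$. Its fixed point defines $H$:
$$H(\theta,I)=K\big(\theta,I,\mu H(\theta,I)\big).\tag{20}$$
The function $H$ is real and holomorphic, being the uniform limit of the iterates starting from $E=0$.

Since $K(\theta,I,0)=\omega\cdot I$, we have $|H-\omega\cdot I|\le2\mu M^2<\varepsilon$. By uniqueness of the fixed point, $H(\theta,0)=0$. Therefore
$$H-\omega\cdot I=\mu H\,A_1\cdot I+\mu^2H^2\,(A_2\cdot I+U)=O(|I|^2),$$
so $H$ has the form (1).

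**Orbits of $H$.** Differentiating (20) gives
$$dH=\tau\,d_{(\theta,I)}K,\qquad\tau=(1-\mu\,\partial_sK)^{-1}.$$
At real points, $\tau\in[2/3,2]$. The quantity $s=\mu H$ is conserved by the flow of $H$. So each orbit of $H$ is an orbit of $K(\cdot,\cdot,s)$, traversed at between $2/3$ and $2$ times the speed.

**Exceptional sets.** The first component of $\mathcal X_s$ is $\omega_1$, so $\partial_{I_1}H=\tau\omega_1$. Thus $I_1\mapsto\mu H$ is monotone, with derivative bounded away from zero. By Fubini's theorem, for measurable $\mathcal N\subset\mathbb T^d\times[-1,1]$ and $r\le R$,
$$\operatorname{Leb}\{(\theta,I)\in\mathbb T^d\times B_r:\ (\theta,\mu H(\theta,I))\in\mathcal N\}\le Cr^{d-1}\operatorname{Leb}\mathcal N.\tag{21}$$

**Proof of (a).** The set
$$\mathcal N=(\mathbb T^d\times\{0\})\ \cup\ \bigcup_{n\ge0}\bigcap_{p\ge2}\mathcal N_{n,1/p}$$
has measure zero. By (21), almost every initial condition satisfies $(\theta,\mu H)\notin\mathcal N$. For such a point, Lemma 8 shows that $|I(t)|\to\infty$ along its $K$-orbit as $t\to\pm\infty$. Hence its $H$-orbit leaves $\mathbb T^d\times B_R$ in finite time in both directions.

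**Proof of (b).** Take $\gamma=r^3$ and
$$\mathcal N=\big(\mathbb T^d\times[-r^2,r^2]\big)\ \cup\bigcup_{n:\ 2^n\le r^{-2}}\mathcal N_{n,\gamma}.$$
This set has measure at most $Cr^2+Cr^3\log(1/r)\le Cr^2$. By (21), the corresponding initial conditions have relative measure at most $Cr$ in $\mathbb T^d\times B_r$.

Every other initial condition has $s\in J_n$ for some $n$ with $2^n\le r^{-2}$, and Lemma 8 applies to it. Its orbit leaves $\mathbb T^d\times B_R$ within time
$$C\,4^nq_n^2\gamma^{-3}\lambda_n^{-1}\le\exp\exp(Cr^{-160}).$$
This proves Theorem 2. ∎

**Proof of Corollary 3.** Apply Theorem 2 with $\rho=1$, $R=3$ and $\varepsilon=1/2$. Cauchy's estimates give $|\dot I|\le1/2$. So the time-one map $f$ is defined on $\mathbb T^d\times B_2$. It is analytic and exact symplectic, and $f(\theta,0)=(\theta+\omega,0)$.

If all forward iterates of a point stay in $\mathbb T^d\times B_2$, then its forward orbit under the flow stays in $\mathbb T^d\times B_3$. By Theorem 2(a), such points form a null set. ∎

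## References

[B] A. D. Bruno, *Analytical form of differential equations I*, Trans. Moscow Math. Soc. 25 (1971), 131–288.

[BF] A. Bounemoura, G. Farré, *Positive measure of effective quasi-periodic motion near a Diophantine torus*, arXiv preprint, May 2021.

[CMS] C. Carminati, S. Marmi, D. Sauzin, *There is only one KAM curve*, Nonlinearity 27 (2014); arXiv:1104.2979.

[EFK] L. H. Eliasson, B. Fayad, R. Krikorian, *Around the stability of KAM tori*, Duke Math. J. 164 (2015), 1733–1775.

[FF] G. Farré, B. Fayad, *Instabilities for analytic quasi-periodic invariant tori*, arXiv:1912.01575.

[FK] B. Fayad, R. Krikorian, *Some questions around quasi-periodic dynamics*, Proc. ICM 2018; arXiv:1809.10375.

[FPSS] B. Fayad, J. Paradela, M. Saprykina, T. M. Seara, *On the density of Lyapunov unstable elliptic equilibria*, arXiv:2609.03722.

[FS] B. Fayad, M. Saprykina, *Isolated elliptic fixed points for smooth Hamiltonians*, arXiv:1602.02659.

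[G] M. Garay, *The Herman conjecture*, arXiv:1206.1245.

[GvS] M. Garay, D. van Straten, *The Herman invariant tori conjecture*, arXiv:1909.06053.

[H1] M. Herman, *Simple proofs of local conjugacy theorems for diffeomorphisms of the circle with almost every rotation number*, Bol. Soc. Brasil. Mat. 16 (1985).

[H2] M. Herman, *Some open problems in dynamical systems*, Proc. ICM 1998, Doc. Math. Extra Vol. II, 797–808.

[K] A. N. Kolmogorov, *The general theory of dynamical systems and classical mechanics*, Proc. ICM 1954.

[MS] S. Marmi, D. Sauzin, *A quasianalyticity property for monogenic solutions of small divisor problems*, Bull. Braz. Math. Soc. 42 (2011), 45–74.

[R] H. Rüssmann, *Über die Normalform analytischer Hamiltonscher Differentialgleichungen in der Nähe einer Gleichgewichtslösung*, Math. Ann. 169 (1967), 55–72.

[S] R. V. Sibilev, *A uniqueness theorem for Wolff–Denjoy series*, St. Petersburg Math. J. 7 (1996), 145–168.

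[W] J. Wolff, *Sur les séries $\sum A_k/(z-\alpha_k)$*, C. R. Acad. Sci. Paris 173 (1921).

[ZS] V. E. Zakharov, A. B. Shabat, *Integration of nonlinear equations of mathematical physics by the method of inverse scattering II*, Funct. Anal. Appl. 13 (1979).
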